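\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=30mm]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\dom}{\operatorname{dom}}

\begin{document}

\noindent{\Large\bfseries\scshape Layouts of Expander Graphs from Scratch}

\bigskip
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\noindent\emph{Abstract.} Dujmovi\'c, Sidiropoulos and Wood obtained bipartite expanders that are 3-monotone and have 3-page, 2-queue and 4-track layouts and simple thickness 2. Their proof rests on the deep theorem of Bourgain and Yehudayoff that $O(1)$-monotone expanders exist. We give a short proof of all these results, including the existence of $O(1)$-monotone expanders, using only elementary linear algebra. The construction is deterministic and takes polynomial time.

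\section{Introduction}

Expanders are sparse graphs in which every set of vertices that is not too large has many neighbours; see \cite{HLW} for a survey. This paper concerns how neatly an expander can be laid out along a line. Let $G$ be a bipartite graph with colour classes $A$ and $B$ of equal size, and let $\epsilon>0$. Call $G$ a \emph{bipartite $\epsilon$-expander} if $|N(S)|\geq(1+\epsilon)|S|$ whenever $S\subseteq A$ and $|S|\leq|A|/2$, where $N(S)$ denotes the neighbourhood of $S$. It is \emph{two-sided} if the same holds for subsets of $B$.

\subsection{Monotone Layouts}

A \emph{monotone map} is a strictly increasing partial function from one ordered set to another. A bipartite graph with ordered colour classes is \emph{$d$-monotone} if its edge set is a union of $d$ matchings, each the graph of a monotone map.

Dvir and Shpilka \cite{DS} used cyclic shifts to build $O(\log n)$-monotone expanders. Dvir and Wigderson \cite{DW} lowered $\log n$ to any fixed iterate of the logarithm by means of a monotone replacement product. A constant was reached by Bourgain and Yehudayoff \cite{B,BY}. Their proof studies the M\"obius action of $\mathrm{SL}_2(\mathbb R)$, using the strong Tits alternative, a product-growth theorem and harmonic analysis; see \cite{BIS} for a generalisation. We know of no earlier elementary proof. Sections~\ref{Rotations}--\ref{Pruning} give one, with the following constants.

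\begin{thm}\label{Monotone}
There exist arbitrarily large $2^{52}$-monotone two-sided bipartite $\frac14$-expanders.
\end{thm}

Taking the result of Bourgain and Yehudayoff as given, Dujmovi\'c, Sidiropoulos and Wood \cite{DSW} proved the next four theorems with an unspecified expansion constant. Our proofs assume neither paper. Throughout, let $\epsilon_0:=2^{-55}$.

\begin{thm}\label{Three}
There exist arbitrarily large $3$-monotone two-sided bipartite $\epsilon_0$-expanders.
\end{thm}

These graphs have maximum degree 3, since each is a union of three matchings.

\subsection{Book Embeddings}

Given an ordering of the vertices of a graph, edges $uv$ and $u'v'$ \emph{cross} if $u<u'<v<v'$, and \emph{nest} if $u<u'<v'<v$. A \emph{$k$-page book embedding} is a vertex ordering together with a partition of the edges into $k$ sets, none containing a crossing pair. It is \emph{$k$-pushdown} if these sets are matchings. Separators in such graphs govern certain simulations of Turing machines \cite{GKS}.

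\begin{thm}\label{Page}
The graphs in Theorem~\ref{Three} have $3$-pushdown book embeddings.
\end{thm}

\subsection{Queue Layouts}

A \emph{$k$-queue layout} \cite{HR} is a vertex ordering together with a partition of the edges into $k$ sets, none containing a nested pair.

\begin{thm}\label{Queue}
The graphs in Theorem~\ref{Three} have $2$-queue layouts.
\end{thm}

\subsection{Track Layouts}

A \emph{$k$-track layout} divides the vertices into $k$ ordered independent sets, called \emph{tracks}, so that no edges $uv$ and $u'v'$ have $u<u'$ in one track and $v'<v$ in another.

\begin{thm}\label{Track}
The graphs in Theorem~\ref{Three} have $4$-track layouts.
\end{thm}

\subsection{Discussion}

\paragraph{Thickness:} A graph has \emph{simple thickness} at most $k$ if it can be drawn, with any two edges crossing at most once, so that its edges split into $k$ crossing-free classes. If the edges can be drawn straight, then it has \emph{geometric thickness} at most $k$. In \cite{DSW} the expanders are shown to have simple thickness 2, and geometric thickness 2 after subdivision. Here no subdivision is needed.

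\begin{thm}\label{Thick}
The graphs in Theorem~\ref{Three} have geometric thickness, and hence simple thickness, at most $2$.
\end{thm}

\paragraph{Tightness:} As noted in \cite{DSW}, the numbers of matchings, pages, queues, tracks and classes in Theorems~\ref{Three}--\ref{Thick} are optimal. Lowering any of them forces planarity \cite{BK,HR,DujW}, and large expanders are not planar (Appendix~\ref{Separators}).

\paragraph{Method:} We iterate the zig-zag product of Reingold, Vadhan and Wigderson \cite{RVW}, with the vertices ordered as in \cite{DW}. The new ingredient is an \emph{unrolling} step, which makes each round cost a small additive error instead of a constant factor. The errors form a geometric series, so any number of rounds is affordable. All the layouts then come from placing the resulting maps on the rungs of a ladder.

\section{Rotations}\label{Rotations}

Let $[n]:=\{0,\dots,n-1\}$. A partial map $g$ from $[n]$ to itself has an $n\times n$ matrix $M_g$, where $M_g(y,x)=1$ if $g(x)=y$, and $M_g(y,x)=0$ otherwise. Composition of maps corresponds to multiplication of matrices. Write $\|\cdot\|$ for the Euclidean operator norm, so that $\|M_g\|\leq1$ if $g$ is injective. Let $J_n$ be the $n\times n$ matrix with all entries $\frac1n$.

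The \emph{matrix} of a list of partial maps on $[n]$, in which repetition is allowed, is the average $M$ of their matrices. The \emph{error} of the list is $\|M-J_n\|$.

A \emph{rotation} of $[m]$ is a map $q\mapsto(q+a)\bmod m$. The next lemma is the cyclic case of a theorem of Alon and Roichman \cite{AR}. We include the standard greedy proof; compare \cite{WX}.

\begin{lem}\label{Rot}
If $m,\ell\geq2$ and $t\geq4\ell^2\ln(2m)$ are integers, then some list of $2t$ rotations of $[m]$ has error at most $1/\ell$.
\end{lem}

\begin{proof}
Consider the rotations by $\pm a_1,\dots,\pm a_t$. Their matrix is a symmetric circulant, so the error is the maximum over $1\leq r<m$ of $|\lambda_r|$, where $\lambda_r:=\frac1t\sum_i\cos(2\pi ra_i/m)$. Put $\mu:=\frac1{2\ell}$ and
\[
\Phi_j:=\sum_{r=1}^{m-1}\ \sum_{\sigma=\pm1}\ \prod_{i=1}^{j}\bigl(1+\sigma\mu\cos(2\pi ra_i/m)\bigr).
\]
Given $a_1,\dots,a_{j-1}$, the average of $\Phi_j$ over $a_j\in[m]$ is $\Phi_{j-1}$. So we can choose the $a_j$ in turn with $\Phi_t\leq\Phi_0<2m$. Each product in $\Phi_t$ is positive, and hence less than $2m$. Since $\ln(1+z)\geq z-z^2$ for $|z|\leq\frac12$, taking logarithms gives $\sigma\mu t\lambda_r-\mu^2t\leq\ln(2m)$ for both signs $\sigma$. Therefore $|\lambda_r|\leq\mu+\frac{\ln(2m)}{\mu t}\leq\frac1\ell$.
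\end{proof}

\section{Unrolling}\label{Unrolling}

Dvir and Wigderson \cite{DW} observed that monotone maps $g_0,\dots,g_{D-1}$ merge into the single map $(c,x)\mapsto(c,g_c(x))$, which is monotone in the lexicographic order. Adding a few rotations of the coordinate $c$ then gives an expander of smaller degree. The obstacle to repeating this is that rotations wrap around. Each splits into two monotone maps, but on average these are defined on only half of the points, a constant-factor loss in every round. Instead, we unroll the circle $\ell$ times and discard only the last turn.

Call a partial map $g$ on $[n]$ \emph{cyclic} if it has a \emph{lift}, meaning a strictly increasing function $\hat g:\dom g+n\Z\to\Z$ such that
\[
\hat g(z+n)=\hat g(z)+n\quad\text{and}\quad \hat g(z)\equiv g(z\bmod n)\pmod n
\]
for all $z$ in its domain. Rotations and monotone maps are cyclic. So is a composition of cyclic maps, since the lifts can be composed.

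Adding a multiple of $n$ to $\hat g$, we always arrange that $\hat g(x_0)\in[n]$, where $x_0$ is the least element of $\dom g$ (if there is one). Every $x\in\dom g$ has $x_0\leq x<x_0+n$, so
\begin{equation}\label{range}
0\leq\hat g(x)<2n\qquad\text{for all }x\in\dom g.
\end{equation}
In particular, $g$ is the union of two monotone maps, one defined where $\hat g(x)<n$ and the other where $\hat g(x)\geq n$.

\begin{lem}\label{Step}
Let $g_0,\dots,g_{D-1}$ be cyclic maps on $[n]$ with error at most $\eta$. Let $\ell\geq2$ be an integer and put $m:=D\ell$. If some list of $d$ rotations of $[m]$ has error at most $1/\ell$, then some list of $d^2$ cyclic maps on $[mn]$ has error at most $\eta+3/\ell$.
\end{lem}

\begin{proof}
Define a partial map $R$ on $[mn]$ by
\[
R\bigl((c\ell+u)n+x\bigr):=(c\ell+u)n+\hat g_c(x)
\qquad\text{for }c\in[D],\ u\in[\ell-1],\ x\in\dom g_c.
\]
Cut $[mn]$ into $D$ intervals of length $\ell n$. Where it is defined on interval $c$, the map $R$ is $c\ell n+z\mapsto c\ell n+\hat g_c(z)$, which is strictly increasing. Its values stay in that interval, by \eqref{range} and since $u\leq\ell-2$. Thus $R$ is monotone.

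For each rotation $q\mapsto q+a$ in the given list, let $\rho_a$ be the rotation of $[mn]$ by $an$. The new list consists of the $d^2$ maps $\rho_a\circ R\circ\rho_b$, all of which are cyclic.

To bound its error, identify $qn+x\in[mn]$ with $(q,x)\in[m]\times[n]$. Let $M$ be the matrix of $g_0,\dots,g_{D-1}$, and let $H$ be the matrix of the given rotations. Put $K:=H\otimes I_n$ and $P:=J_m\otimes I_n$. The new list has matrix $KM_RK$. Since $\|K-P\|\leq1/\ell$, and each of $K,P,M_R$ has norm at most 1,
\[
\|KM_RK-PM_RP\|\leq 2/\ell.
\]
For $x,y\in[n]$, the number of points with second coordinate $x$ that $R$ sends to points with second coordinate $y$ is $(\ell-1)D\,M(y,x)$. Dividing by $m^2$ gives the entry of $PM_RP$ in any row $(q',y)$ and column $(q,x)$. That is,
\[
PM_RP=J_m\otimes(1-\tfrac1\ell)M.
\]
Since $J_{mn}=J_m\otimes J_n$, we have $\|PM_RP-J_{mn}\|=\|(1-\frac1\ell)M-J_n\|\leq\eta+\frac1\ell$. The triangle inequality finishes the proof.
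\end{proof}

\begin{lem}\label{Iterate}
For all integers $k\geq0$ and $\ell\geq256$, there is a positive multiple $n$ of $4^k$ and a list of $4\ell^6$ cyclic maps on $[n]$ with error at most $6/\ell$.
\end{lem}

\begin{proof}
Use induction on $k$, for all $\ell$ at once. For $k=0$, take $n=1$ and copies of the identity. For $k\geq1$, the case $(k-1,2\ell)$ supplies $D=256\ell^6$ cyclic maps with error at most $3/\ell$. Let $m:=D\ell=256\ell^7$. Since $\ell\geq256$, we have $4\ln(2m)\leq36\ln\ell\leq\ell$. So Lemma~\ref{Rot} applies with $t=\ell^3$, and gives $2\ell^3$ rotations of $[m]$ with error at most $1/\ell$. Lemma~\ref{Step} now gives $4\ell^6$ cyclic maps with error at most $6/\ell$. The size of the ground set has been multiplied by $m$, which is divisible by 4.
\end{proof}

\section{Pruning}\label{Pruning}

Because the maps are partial, a list with small error may leave some points with few neighbours or none. We remove such points by a familiar deletion argument; compare Alon and Chung \cite{AC}. Say that monotone maps $f_1,\dots,f_d$ on $[n]$ are \emph{expanding} if the inverse of each one is also in the list, and
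\[
|f_1(U)\cup\dots\cup f_d(U)|\geq\tfrac54|U|\qquad\text{for all }U\subseteq[n]\text{ with }|U|\leq n/2.
\]

\begin{lem}\label{Prune}
For infinitely many $n$, there is an expanding list of $2^{52}$ monotone maps on $[n]$.
\end{lem}

\begin{proof}
Lemma~\ref{Iterate} with $\ell=256$ gives arbitrarily large multiples $n$ of 4, and $2^{50}$ cyclic maps on $[n]$ whose matrix $M$ satisfies $\|M-J_n\|\leq\frac1{32}$. The matrix $W:=\frac12(M+M^{\mathsf T})$ satisfies the same bound. Hence the weights $w(S,T):=\sum_{x\in S,\,y\in T}W(x,y)$ satisfy
\begin{equation}\label{mix}
\Bigl|w(S,T)-\frac{|S||T|}{n}\Bigr|\leq\frac{\sqrt{|S||T|}}{32}\qquad\text{for all }S,T\subseteq[n].
\end{equation}

Start with $V=[n]$. While some $x\in V$ has $w(\{x\},V)<\frac23$, delete one such $x$ from $V$. Suppose that at some moment the set $Z$ of deleted points has size $n/4$. The deletion rule gives $w(Z,V)<\frac23\cdot\frac n4=\frac n6$, whereas \eqref{mix} gives $w(Z,V)\geq\frac{3n}{16}-\frac n{64}>\frac n6$. So the process stops with $|V|>3n/4$.

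Split each cyclic map into two monotone maps, and add the inverses of these. Restrict all $2^{52}$ maps to arguments and values in $V$. Let $U\subseteq V$ with $0<|U|\leq|V|/2$, and let $T$ be the union of the images of $U$. Then $T$ contains every $y\in V$ with $W(x,y)>0$ for some $x\in U$. By \eqref{mix},
\[
\tfrac23|U|\leq w(U,V)=w(U,T)\leq\tfrac12|T|+\tfrac1{32}\sqrt{|U||T|}.
\]
If $|T|\leq\frac54|U|$, then the right side is at most $(\frac58+\frac5{128})|U|<\frac23|U|$, a contradiction. Thus the list is expanding once $V$ is relabelled in increasing order.
\end{proof}

Take two copies of $[n]$, and join $x$ in the first to each $f_i(x)$ in the second. This proves Theorem~\ref{Monotone}.

\section{The Ladder}\label{Ladder}

Let $f_1,\dots,f_d$ be an expanding list of monotone maps on $[n]$, and let $f_0$ and $f_{d+1}$ be the identity. Put $k:=d+2$. Define a bipartite graph $G$ with colour classes
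\[
A:=\{a_{i,v}:i\in[k],\,v\in[n]\}\quad\text{and}\quad B:=\{b_{i,v}:i\in[k],\,v\in[n]\}.
\]
Its edges are the \emph{rails} $a_{i,v}b_{i+1,v}$ and $a_{i,v}b_{i-1,v}$, and the \emph{rungs} $a_{i,v}b_{i,f_i(v)}$, whenever these are defined. For each $v$, the rails with second index $v$ form two paths. The rungs given by $f_0$ and $f_{d+1}$ close these paths into a cycle $C_v$ of length $2k$. The cycles $C_v$ partition the vertex set.

This construction is a streamlined form of the generalised unraveling in \cite{DSW}, which extends an idea of Kannan \cite{K}. It is also close to the replacement product suggested by a referee in the closing note of \cite{DSW}. Here all the cycles have the same length, which shortens the counting argument of \cite{DSW} to the following.

\begin{lem}\label{Expands}
$G$ is a two-sided bipartite $\frac1{5k}$-expander.
\end{lem}

\begin{proof}
Exchanging $A$ and $B$ replaces each $f_i$ by its inverse, so it suffices to consider $S\subseteq A$ with $|S|\leq kn/2$. Let $U$ be the set of $v\in[n]$ such that $S$ contains all $k$ vertices of $A\cap C_v$. Let $U'$ be the set of $v$ such that $S$ contains some but not all of them. Then $|U|\leq n/2$ and $|S|\leq k(|U|+|U'|)$. Define
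\[
e_v:=|N(S)\cap C_v|-|S\cap C_v|\quad\text{and}\quad e:=\sum_ve_v=|N(S)|-|S|.
\]

Orient $C_v$. The successors of the vertices in $S\cap C_v$ are distinct and lie in $N(S)$, so $e_v\geq0$. If $v\in U'$, then $C_v$ has consecutive vertices $a,b,a'$ with $a\in A\setminus S$ and $a'\in S$. Here $b$ is a further vertex of $N(S)$, so $e_v\geq1$. If $v\notin U\cup U'$ and $v=f_i(u)$ for some $u\in U$, then $S\cap C_v=\emptyset$ and $b_{i,v}\in N(S)$, so again $e_v\geq1$.

Hence $e\geq|U'|$ and $e\geq|\bigcup_if_i(U)\setminus U|\geq\frac14|U|$. Thus $5e\geq|U|+|U'|\geq|S|/k$.
\end{proof}

\section{The Main Proofs}

Form $G$ from the maps in Lemma~\ref{Prune}. Since $5(2^{52}+2)<2^{55}$, Lemma~\ref{Expands} shows that $G$ is a two-sided bipartite $\epsilon_0$-expander. It remains to exhibit the layouts.

\begin{proof}[Proof of Theorems~\ref{Three} and \ref{Page}]
Order $A$ and $B$ lexicographically by $(i,v)$. The edges of $G$ are given by the three monotone maps that send $(i,v)$ to $(i+1,v)$, to $(i-1,v)$, and to $(i,f_i(v))$. So $G$ is 3-monotone. Now list $A$ in increasing order, followed by $B$ in decreasing order. Any two edges from the same matching nest, and so do not cross. This is a 3-pushdown book embedding.
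\end{proof}

For the other layouts, rename $a_{i,v}$ as $(i,\,i\bmod2,\,v)$ and $b_{i,v}$ as $(i,\,(i+1)\bmod2,\,v)$. The vertices are now the triples $(i,s,v)\in[k]\times[2]\times[n]$; call $i$ the \emph{column}. The rails join $(i,s,v)$ to $(i+1,s,v)$. The rungs in column $i$ form a monotone matching between the \emph{blocks} $\{(i,0,v):v\in[n]\}$ and $\{(i,1,v):v\in[n]\}$.

\begin{proof}[Proof of Theorem~\ref{Queue}]
Order the triples lexicographically. The ends of each rail are exactly $2n$ positions apart, so no two rails nest. Rungs in different columns occupy disjoint intervals. Two rungs in the same column have their left ends in the same order as their right ends. So no two rungs nest.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Track}]
We use the colouring that \cite{DSW} applies to the wall: put $(i,s,v)$ in track $(i+2s)\bmod4$. Within a track, $i$ determines $s$, so we may order the track lexicographically by $(i,v)$. No edge has both ends in one track. The edges between tracks $j$ and $j+1$ (modulo 4) are rails, and from track $j$ they follow the monotone map $(i,v)\mapsto(i+1,v)$. The edges between tracks $j$ and $j+2$ are rungs, which preserve columns and are monotone within each column. So the edges between any two tracks form a monotone matching.
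\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thick}]
Place $(i,s,v)$ at the point $(in+v,\ sn+v)$, and draw the edges straight. For fixed $s$ and $v$, the vertices $(i,s,v)$ lie in order of $i$ on a horizontal line containing no other vertex. So the rails cross neither each other nor any vertex. The columns lie in disjoint vertical strips. In each strip, the two blocks lie on two lines of slope 1, both in increasing order of $v$. By monotonicity, the rungs cross neither each other nor any vertex. No rung is horizontal, so a rung meets a rail at most once.
\end{proof}

\section{Open Problems}

We have not tried to optimise $\epsilon_0$. How large can the expansion of arbitrarily large 3-monotone bipartite graphs be?

The graphs of Bourgain and Yehudayoff come from a fixed family of smooth maps of an interval. They exist in every large size, and the neighbours of a vertex can be computed in polylogarithmic time. These additional features are not claimed here. Can the pruning step be avoided, so that an equally short proof yields them too?

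\subsection*{Note}

Our graphs can be constructed deterministically in time polynomial in their size. Indeed, for $k\geq1$, every modulus and list length in the recursion of Lemma~\ref{Iterate} is at most the final value of $n$, and there are $O(\log n)$ rounds. In Lemma~\ref{Rot} we have $\Phi_0=2m-2$, so it is enough to choose $a_j$ with $\Phi_j\leq\Phi_{j-1}+1/t$, which needs only polynomially many bits of precision. The pruning is greedy and keeps most of the points.

\appendix
\section{Separators}\label{Separators}

This appendix is used only for tightness. Lipton and Tarjan \cite{LT} proved that the vertices of an $N$-vertex planar graph with non-negative vertex weights can be partitioned into sets $V_1,V_2,Z$ such that $|Z|=O(\sqrt N)$, no edge joins $V_1$ to $V_2$, and each $V_i$ has at most half of the total weight.

Suppose that a bipartite $\epsilon$-expander with $|A|=|B|=n$ is planar. Give weight 1 to the vertices of $A$ and weight 0 to those of $B$, and let $S_i:=V_i\cap A$. Then $|S_i|\leq n/2$ and $N(S_1)\cap N(S_2)\subseteq Z$, so
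\[
(1+\epsilon)(n-|Z|)\leq|N(S_1)|+|N(S_2)|\leq n+|Z|.
\]
Thus $|Z|\geq\epsilon n/(2+\epsilon)$, which bounds $n$ in terms of $\epsilon$.

\end{document}
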